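\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\AN}{\mathrm{AN}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\HZ}{H\underline{\mathbb{Z}}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\MUR}{MU_{\mathbb{R}}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[The Adams--Novikov vanishing curve]{The Adams--Novikov vanishing curve of connective spectra is not $O(\sqrt n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at the prime $2$ and for infinitely many $n$, some connective spectrum has a non-zero homotopy class of degree $n$ whose Adams--Novikov filtration is at least $\frac13\sqrt{n\log n/\log\log n}$. Hence the square-root law expected by Hopkins and Smith fails as a uniform $O(\sqrt n)$ bound. The proof determines, asymptotically, the order of nilpotence of Euler classes in localized norms of Real bordism, for all cyclic $2$-groups.
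\end{abstract}

\maketitle

\section{Introduction}
In this paper we prove that the vanishing curve given by the nilpotence theorem \cite{DHS} is not bounded by any multiple of the square root.

Let $\AN(n)$ be the largest Adams--Novikov filtration of a non-zero homotopy class of degree at most $n$ in a connective $2$-local spectrum. Hopkins and Smith recast the nilpotence theorem as the sublinear growth of the vanishing curve, and a heuristic argument led them to expect growth like $\sqrt n$ \cite{HOPKINS}. The formulation $\AN(n)=o(n)$ is due to Mathew \cite[Section 3]{MATHEW}; see also \cite[Appendix B]{BHS}. We answer in the negative the question of whether $\AN(n)=O(\sqrt n)$. Namely (Theorem \ref{MAIN}), along an infinite sequence of degrees,
$$\AN(n)\geq \Big(\frac12-o(1)\Big)\sqrt{\frac{n\log n}{\log\log n}}.$$
We know of no earlier lower bound that grows faster than $\sqrt n$. Notice that our spectra are not spheres. Notice also that the estimate is compatible with the form $n^{1/2+o(1)}$ in which Burklund states the Hopkins--Smith conjecture for the sphere \cite[Conjecture 2.2]{BIG}. We do not decide that conjecture.

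The main step concerns the norm $MU^{((G))}$ of Real bordism \cite{HHR} for $G=C_{2^m}$, localized at a height $h$ divisible by $2^{m-1}$. Duan, Li and Shi \cite{DLS} found a horizontal vanishing line of filtration $2^{h+m}-2^m+1$ in its homotopy fixed point spectral sequence. They conjectured that the same line is sharp for Lubin--Tate theory. The evidence was the group $C_2$, and the group $C_4$ at heights $2$ and $4$ (see \cite{HSWX}). For a general $m$, restriction to $C_2$ only gives the lower bound $2^{h+1}-1$. We obtain, for the localized norm, the lower bound $(1-o(1))2^{h+m}$. The factor $2^{m-1}$ gained here is what breaks the square-root law.

The paper is organized in the following way.

Section \ref{BASIC} fixes the notation, and Section \ref{PROPERTIES} proves the properties of quotients of $MU^{((G))}$ that we need.

Section \ref{CFOUR} deals with the group $C_4$. A parity argument shows that the $j$-th power of the Euler class of the sign representation has filtration at least $j-2$ in the filtration by polynomial degree (Theorem \ref{PARITY}). Consequently, modulo the generators of small weight, it is highly divisible by the Euler class of the faithful representation.

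In Section \ref{EULER} we combine this divisibility with the transchromatic equivalence of Meier, Shi and Zeng \cite{MSZ}, and argue by induction on the group. The outcome (Theorem \ref{ORDER}) is that, for $h=2^{m-1}f$, the Euler class of a free representation $V$ can vanish at height $h$ only if
$$\dim V\geq \big(1-mf\,2^{m+2-f}\big)\,2^{h+m}.$$

In Section \ref{FILTRATION} we turn these Euler classes into homotopy classes of large Adams--Novikov filtration. Section \ref{FURTHER} lists some questions left open.

\section{Basic notions}\label{BASIC}
All spectra and abelian groups are localized at $2$. An equivariant spectrum is {\em $n$-connective} if its homotopy Mackey functors vanish below degree $n$.

\subsection{The vanishing curve}
Let $I\to S^0$ be the fibre of the unit $S^0\to MU$. A class in $\pi_*X$ has {\em Adams--Novikov filtration at least $s$} if it lifts to $\pi_*(I^{\wedge s}\wedge X)$. The spectrum $BP$ defines the same filtration.

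\begin{definition}
$\AN(n)$ is the greatest $s$ for which there are a connective spectrum $X$ and a non-zero class in $\pi_iX$, $i\leq n$, of filtration at least $s$.
\end{definition}

\subsection{Euler classes}
We write $G=G_m=C_{2^m}$ and $k=2^{m-1}$, and we fix a generator $\gamma$ of $G$. We denote by $\rho_H$ the regular representation of $H$, with $\rho=\rho_{C_2}$, and by $\sigma$ the sign representation of the group under consideration. A representation $V$ is {\em free} if the action on its unit sphere $S(V)$ is free. The Euler class $a_V\colon S^0\to S^V$ has the following properties.
\begin{enumerate}
\item[(E1)] A class is divisible by $a_V$ if and only if its restriction to $S(V)_+$ is zero.
\item[(E2)] If $V$ is free and $\dim V\leq\dim V'$, then $a_V$ divides $a_{V'}$, because there is an equivariant map $S(V)\to S(V')$.
\item[(E3)] The class $a_\sigma$ acts as zero on anything induced from a proper subgroup. In particular it kills transfers from proper subgroups.
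\end{enumerate}

\subsection{Norms of Real bordism}
Our references are \cite{HHR,HUKRIZ}. Let
$$R=R_m=MU^{((G))}=N_{C_2}^G\MUR.$$
As a $C_2$-spectrum it is the smash product of $k$ copies of $\MUR$, numbered $0,\dots,k-1$. The element $\gamma$ takes each factor to the next one, and the last one to the first one through complex conjugation. Restriction is an isomorphism
$$L_m:=\pi^{C_2}_{*\rho}R_m\cong\pi_{2*}(MU^{\wedge k}).$$
An element $w\in\pi_{i\rho}^{C_2}R$ has {\em weight} $i$, and has a norm $N(w)\in\pi^G_{i\rho_G}R$. Elements of $L_m$ will always be homogeneous.

Let $v_l\in L_1$ be the coefficient of $z^{2^l}$ in the $2$-series. We complete the $v_l$, $l\geq1$, to a set of polynomial generators of $L_1$ by elements $x_i$ of weight $i\neq 2^l-1$, to be chosen in Lemma \ref{CARRY}. Under the geometric fixed point map $\Phi\colon L_1\to\pi_*MO$, the $v_l$ go to zero and the $x_i$ go to polynomial generators. We regard $L_1$ inside $L_m$ through the factor $0$.

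Let $t_l\in L_2$ be the coefficient of $z^{2^l}$ in the strict isomorphism between the formal group laws of the two factors. For $m\geq2$ we regard $t_l$ inside $L_m$ through the factors $0$ and $1$. For $m=1$ we put $t_l=v_l$. Then
$$L_m=\Z_{(2)}[\gamma^ax_i,\gamma^at_l\colon 0\leq a<k].$$
Indeed, the indecomposables of $H_{2i}(MU^{\wedge k})$ have a basis $c_0,\dots,c_{k-1}$, given by the coefficients of the $k$ logarithms. If $i\neq2^l-1$, then $\gamma^ax_i$ is a unit multiple of $c_a$. If $i=2^l-1$, the indecomposables of $L_m$ are the vectors with even sum of coordinates. Up to sign, the conjugates of $t_l$ give the basis $c_0-c_1,\dots,c_{k-2}-c_{k-1},c_{k-1}+c_0$ of this lattice.

Let $A=S^0[G\cdot x_i,G\cdot t_l]\to R$ be the corresponding map from the twisted monoid ring. The spectrum $A$ is a wedge indexed by the orbits of monomials, taken up to sign. A monomial of weight $i$ and stabilizer $H\supset C_2$ contributes $G_+\wedge_HS^{(2i/|H|)\rho_H}$. The Reduction Theorem of Hill, Hopkins and Ravenel \cite[Section 6]{HHR} says that
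\begin{equation}\label{REDUCTION}
S^0\wedge_AR\simeq\HZ.
\end{equation}

\begin{remark}
The choice of generators does not matter in \eqref{REDUCTION}. The map $A\to R$ takes the filtration by dimension to the slice filtration. By the Slice Theorem, the associated graded of the latter is $A\wedge\HZ$. A filtered base change along $A\to S^0$ gives \eqref{REDUCTION}.
\end{remark}

\subsection{Quotient modules}
In Sections \ref{BASIC}--\ref{EULER}, smash products of $R$-modules are taken over $R$. For $w\in L_m$, let $R/(G\cdot w)=S^0\wedge_{S^0[G\cdot w]}R$. It is the norm, relative to $R$, of the $C_2$-equivariant cofibre $R/w$. Quotients by several elements are smash products of such modules.

We fix an integer $f\geq2$ and put $e=2^f-1$. We shall use the modules
$$P=P_m=R/(G\cdot x_i\colon i\neq2^l-1),\qquad M=M_m=P/(G\cdot t_l\colon l\neq f).$$
The second one is a form of the spectrum $BP^{((G))}\langle f,f\rangle$ of \cite{BHLSZ}. The {\em degree} of a monomial is its number of variables, counted with multiplicity. The module $M=S^0[G\cdot t_f]\wedge_AR$ is filtered by degree:
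$$F^dM=S^0[G\cdot t_f]_{\geq d}\wedge_AR,\qquad \gr^dM=S^0[G\cdot t_f]_d\wedge\HZ.$$
We write $\Delta=N(t_f)$. The class $\Delta^r$ has a canonical lift to $F^{rk}M$.

A module is {\em pointed} if it comes with a map from $R$, that is, with a class $1$. Quotients are pointed. We say that $c\in\pi^G_\star R$ {\em vanishes in} $X$ if $c\cdot1=0$ in $\pi_\star^GX$.

\begin{definition}
For pointed modules $X,Y$ and a representation $W$, we write $X\prec_WY$ if there is an $R$-linear map $X\to S^W\wedge Y$ sending $1$ to $a_W\cdot1$.
\end{definition}

In that case, if $c$ vanishes in $X$ then $a_Wc$ vanishes in $Y$. These relations can be composed and smashed together, and then the representations add up. They can also be normed to a larger group, and then $W$ is replaced by the induced representation.

\section{Properties}\label{PROPERTIES}
In this section $m\geq2$, $h=kf$ and $g=h/2$. Let
$$\varphi\colon L_m\to\F_2[t]$$
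be the ring map that sends all the conjugates of $t_f$ to $t$, and the other generators to zero. It is $G$-invariant. We denote by $w_l\in L_m$ the image of $t_l\in L_2$ under the canonical $C_4$-map $R_2\to R_m$, which uses the factors $0$ and $k/2$.

\subsection{Norms modulo transfers}

\begin{lemma}\label{NORMS}
We have $2a_\sigma=0$ in $\pi_\star^GR$. If $w\in L_m$ has weight $i$, then
$$a_\sigma N(w)=a_\sigma\sum N(\mu),$$
where $\mu$ runs over a set of monomials of weight $i$ in the $x_j$ and $t_l$. This set contains a power of $t_f$ if and only if $\varphi(w)\neq0$.
\end{lemma}

\begin{proof}
Filter $R=A\wedge_AR$ by the dimension of the monomials, and use \eqref{REDUCTION}. The layers of dimension less than $i|G|$ do not contribute to $\pi^G_{i\rho_G}R$, because $[S^{l\rho_H},\HZ]^H=0$ for $l>0$. The part of dimension greater than $i|G|$ is $1$-connective after desuspension by $i\rho_G$. Hence $\pi^G_{i\rho_G}R$ is spanned by the classes $N(\mu)$ and by transfers from proper subgroups. For $i=0$ we get $\pi_0^GR=\Z_{(2)}$, where $2$ is a transfer. By (E3), this proves both formulas.

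Now restrict to the trivial group and apply $\varphi$. Transfers go to zero, since they become sums of an even number of conjugates. The class $N(w)$ goes to $\varphi(w)^k$. The last statement follows.
\end{proof}

\subsection{Quotients}

\begin{lemma}\label{QUOT}
For $w\in L_m$, the class $N(w)^2$ acts as zero on $R/(G\cdot w)$, and
$$R/(G\cdot w)\prec_{(2k-2)\sigma}R/N(w).$$
\end{lemma}

\begin{proof}
Multiplication by $w^2$ is null on $R/w$. Its relative norm gives the first statement.

The norm of the null-homotopy of $w$ in $R/w$, with the same time parameter in all the factors, gives a pointed map $R/N(w)\to R/(G\cdot w)$. Let $C$ be its cofibre. The cells of $R/(G\cdot w)$ are indexed by the subsets of $G/C_2$. Those of each cardinality $1,\dots,k-1$ form a layer induced from proper subgroups. On the top cell, our map is a suspension of the diagonal $S^1\to S^{\rho_{G/C_2}}$, whose cofibre has $k-1$ such layers. By (E3), $a_\sigma^{2k-2}$ acts as zero on $C$. Therefore multiplication by $a_\sigma^{2k-2}$ on $R/N(w)$ extends over $R/(G\cdot w)$.
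\end{proof}

\begin{corollary}\label{ABSORB}
If $\varphi(w)=0$, then $M\wedge R/(G\cdot w^2)\prec_{2k\sigma}M$.
\end{corollary}

\begin{proof}
By Lemma \ref{NORMS}, $a_\sigma N(w)^2=a_\sigma\sum N(\mu)^2$, and each $\mu$ contains a generator killed in $M$. By Lemma \ref{QUOT}, this class acts as zero on $M$. So $M/N(w)^2\prec_\sigma M$. Now apply Lemma \ref{QUOT} to $w^2$.
\end{proof}

\subsection{Products}
We need a weak multiplication on $P$. The idea of choosing an ideal closed under a power operation comes from Strickland \cite{STRICKLAND}.

\begin{lemma}\label{CARRY}
Put $C_i=\MUR/x_i$. The generators $x_i$ can be chosen so that there are pointed $\MUR$-linear maps $C_i\wedge C_i\to C_i\wedge C_{2i+1}$.
\end{lemma}

\begin{proof}
Choose $x_i$ arbitrarily when $i$ is even. Given $x=x_i$, we construct $x_{2i+1}$. The complement of the top cell of $C_i\wedge C_i$ folds onto $C_i$. The obstruction to extending the folding map lies in $\pi^{C_2}_{2i\rho+1}C_i$. It lifts to $\pi_{2i\rho+1}^{C_2}\MUR$, because $x$ is not a zero divisor in $L_1$. Since $\pi_{4i+1}MU=0$, the lift has the form $a_\sigma y$, where $y\in L_1$ has weight $2i+1$. Thus there is a pointed map $C_i\wedge C_i\to C_i\wedge\MUR/y$. We can take $x_{2i+1}=y$ as soon as we know that $\Phi y\in\pi_{2i+1}MO$ is indecomposable.

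Let $\xi=\Phi x$ and $Y=\Sigma^iMO$. Modulo $\xi$, the class $\Phi y$ is the analogous obstruction for $MO/\xi$. This obstruction is the cup-$1$ square of $\xi$ (compare \cite[Section 2]{MOORE}). Indeed, the fibre of the unit of $MO/\xi\wedge MO/\xi$ is the pushout of the maps $\xi\wedge1,1\wedge\xi\colon Y\wedge Y\to Y$. They differ by the transposition, which is homotopic to the identity because $2=0$. So the obstruction is the loop formed by this homotopy and the commutativity homotopy of $\xi^2$.

Write $H_*(MO;\F_2)=\F_2[b_1,b_2,\dots]$ and work modulo decomposables. The Hurewicz image of $\xi$ is $b_i$, so that of $\Phi y$ is $Q^{i+1}b_i$. The Thom isomorphism preserves Dyer--Lashof operations \cite[Chapter IX]{LMS}, and $Q^rb_i\equiv\binom{r-1}{i}b_{i+r}$ by \cite{PRIDDY}. Hence $Q^{i+1}b_i\equiv b_{2i+1}$, and $\Phi y$ is indecomposable.
\end{proof}

From now on we use these generators.

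\begin{corollary}\label{REMOVEP}
Let $K$ be a pointed module. A class that vanishes in $M\wedge P\wedge K$ also vanishes in $M\wedge K$.
\end{corollary}

\begin{proof}
In a finite smash product of modules $C_i$, use Lemma \ref{CARRY} to replace a repeated pair of indices $(i,i)$ by $(i,2i+1)$. The number of factors does not change, the set of indices that occur does not decrease, and the sum of the indices increases. So the process stops, with a product of distinct $C_i$. Hence every such finite product has a pointed map to $P_1$, and its norm has a pointed map to $P$.

Write $M=P\wedge M'$. By compactness, the class already vanishes when $P\wedge P$ is replaced by the norm of a finite product. Then it vanishes in $P\wedge M'\wedge K$.
\end{proof}

\subsection{Geometric fixed points}
The next result is the transchromatic equivalence of Meier, Shi and Zeng \cite{MSZ}, which we check for our generators. We identify $G/C_2$ with $G_{m-1}$.

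\begin{lemma}\label{TRANS}
There are equivalences of $G/C_4$-spectra
$$\Phi^{C_4}F^dM_m\simeq\Phi^{C_2}F^{\lceil d/2\rceil}M_{m-1},$$
compatible as $d$ varies, which match the classes $\Delta^r$. Moreover, in $R_2$ we have $\Phi^{C_4}N(t_l)=0$.
\end{lemma}

\begin{proof}
Geometric fixed points are symmetric monoidal and compatible with norms. So the commutative rings $\Phi^{C_4}R_m$ and $\Phi^{C_2}R_{m-1}$ are both $N_1^{G/C_4}MO$. The norm from $C_2$ to $C_4$ induces a map of commutative rings
$$MO^{\wedge k}=\Phi^{C_2}R_m\longrightarrow\Phi^{C_4}R_m=MO^{\wedge k/2}.$$
It is the identity on the first $k/2$ factors, and it is invariant under the generator $\gamma^{k/2}$ of $C_4$. Thus it multiplies the factor $a$ with the factor $a+k/2$. It sends $\Phi x_i$ to $\Phi x_i$. If $m\geq3$, it sends $\Phi t_l$ to $\Phi t_l$. If $m=2$, it sends $\Phi t_l$ to $0=\Phi v_l$, because the isomorphism between the two formal group laws becomes the identity.

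The maps from twisted monoid rings are products of norms of maps from free associative algebras, so they are determined by the images of the generators. It follows that $\Phi^{C_4}(A\to R)$ for the group $G_m$ is equivalent to $\Phi^{C_2}(A\to R)$ for $G_{m-1}$. Finally, the $C_4$-invariant monomials of degree $2d$ for $G_m$ correspond to the monomials of degree $d$ for $G_{m-1}$, and the other monomials disappear.
\end{proof}

\subsection{Heights}

\begin{lemma}\label{HEIGHT}
We have $\varphi(v_h)\neq0$ and $\varphi(w_g)\neq0$, while $\varphi(v_l)=0$ for $l<h$.
\end{lemma}

\begin{proof}
Since $\varphi$ is invariant, the formal group laws of all the factors become a single law over the field $\F_2(t)$. The isomorphisms between consecutive factors become a single automorphism $\theta$. By looking at weights, $\theta(z)=z+tz^{2^f}+\cdots$. Since $\gamma^k$ is complex conjugation, $\theta^k=-1$ in the endomorphism ring of the law.

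For a non-zero endomorphism $\psi$, let $2^{\nu(\psi)}$ be its order of vanishing at $z=0$. Then $\nu$ is additive under composition and $\nu(\theta-1)=f$. In the cyclotomic ring $\Z[X]/(X^k+1)$, the element $2$ is a unit multiple of $(X-1)^k$, and $X^{k/2}-1$ is a unit multiple of $(X-1)^{k/2}$. Therefore $\nu(2)=h$ and $\nu(\theta^{k/2}-1)=g$. The result follows, as $\varphi(w_g)$ is the coefficient of $z^{2^g}$ in $\theta^{k/2}(z)$.
\end{proof}

\section{The group $C_4$}\label{CFOUR}
In this section $m=2$, and $\lambda$ is the faithful representation of dimension $2$.

\subsection{Powers of the sign class}
We have $P=B\wedge_AR$, where $B=S^0[C_4\cdot t_l\colon l\geq1]$. We filter it by degree:
$$F^dP=B_{\geq d}\wedge_AR,\qquad\gr^dP=B_d\wedge\HZ.$$
For a $C_4$-spectrum $Y$, put $T^j(Y)=\pi_0\big((S^{j\sigma}\wedge Y)^{hC_4}\big)$.

\begin{theorem}\label{PARITY}
For every $j\geq2$, the class $a_\sigma^j\cdot1\in T^j(P)$ lifts to $T^j(F^{j-2}P)$.
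\end{theorem}

We first study the connecting map $\partial\colon\gr^{d-1}P\to\Sigma\gr^dP$ over the subgroup $C_2$. A monomial $\mu$ of weight $i$ in the variables $t_l,\gamma t_l$ gives a summand $S^{i\rho}\wedge\HZ$. For $n<0$, the group $\pi_n\big((S^{i\rho}\wedge\HZ)^{hC_2}\big)$ is a cohomology group of $C_2$ in positive degree, and has order at most $2$. So we can write the elements of $\pi_n\big((\gr^dP)^{hC_2}\big)$ as formal sums of monomials of degree $d$, with coefficients in $\F_2$. Let $\kappa$ be the substitution $\gamma t_l\mapsto t_l$ on such sums.

\begin{lemma}\label{FOLD}
In negative degrees, $\kappa\circ\partial=0$.
\end{lemma}

\begin{proof}
The component of $\partial$ from $\mu$ to $\mu'$ is the connecting map obtained, by smashing over $A$ with $R$, from the subquotient of $B$ formed by the two spheres $\mu$ and $\mu'$. This $A$-module splits unless $\mu'=\mu u$ for a variable $u$. In that case it is the suspension, by the sphere $\mu$, of the module formed by $1$ and $u$. So the component is a suspension of a map $\partial_u$ that only depends on $u$.

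The element $\gamma$ acts on the $C_2$-spectrum $S^0\wedge_AR$ by an equivalence that takes $\partial_u$ to $\partial_{\gamma u}$. The groups involved have order at most $2$. Hence $\mu t_l$ and $\mu\,\gamma t_l$ have the same coefficient in $\partial\mu$, and they cancel under $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PARITY}]
We construct classes $z_j\in T^j(F^{j-2}P)$, starting from $z_2=a_\sigma^2\cdot1$, in such a way that $z_{j+1}$ lifts $a_\sigma z_j$. Let $\bar z_j$ be the image of $z_j$ in $T^j(\gr^{j-2}P)$. We have to show that $a_\sigma\bar z_j=0$.

If $j$ is odd, no monomial of degree $j-2$ is invariant. Then $\gr^{j-2}P$ is induced from $C_2$, and (E3) applies.

Let $j$ be even. Again by (E3), it is enough to consider the components of $\bar z_j$ on the invariant monomials $\mu\cdot\gamma\mu$, where $\mu$ is a monomial in the $t_l$. If $\mu$ has weight $i$, this component lies in
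$$T^j(S^{i\rho_{C_4}}\wedge\HZ)=H^{j+4i}(C_4;\Z),$$
where $\gamma$ acts on $\Z$ by $(-1)^i$. The group is zero for $i$ odd, and is $\Z/4$ for $i$ even. In both cases, the kernel of restriction to $C_2$ consists of transfers. So it suffices to prove that the restriction $y$ of $\bar z_j$ to $C_2$ contains no invariant monomial.

The class $a_\sigma$ restricts to zero. For $j=2$ this gives $y=0$. For $j\geq4$, the restriction of $z_j$ maps to zero in $F^{j-3}P$, because $z_j$ lifts $a_\sigma z_{j-1}$. Hence $y$ is in the image of $\partial$, and $\kappa(y)=0$ by Lemma \ref{FOLD}. On the other hand, $y$ is $\gamma$-invariant, so its non-invariant monomials cancel in pairs under $\kappa$. The invariant monomials $\mu\cdot\gamma\mu$ go to the distinct monomials $\mu^2$. Therefore none of them occurs in $y$.
\end{proof}

\begin{corollary}\label{DIVIDE}
Let $g\geq1$ and $K=R_2/(C_4\cdot t_l^2\colon l<g)$. If $j\geq2g$ and $n\leq(2^g-1)(j-2g)$, then $a_\sigma^j\cdot1$ is divisible by $a_\lambda^n$ in $\pi_\star^{C_4}(P_2\wedge K)$.
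\end{corollary}

\begin{proof}
We have $P_2\wedge K=B'\wedge_AR$, where $B'$ is the quotient of $B$ by the monomials divisible by some $t_l^2$ or $\gamma t_l^2$ with $l<g$. A monomial of $B'$ of degree at least $j-2$ contains at least $j-2g$ variables of weight at least $2^g-1$. So the underlying spectrum of $B'_{\geq j-2}\wedge_AR$ is $2n$-connective. By Theorem \ref{PARITY}, the class $a_\sigma^j\cdot1$ restricts to zero on the free complex $S(n\lambda)$, which has dimension $2n-1$. Now use (E1).
\end{proof}

\subsection{Generators of small weight}
The next relation is the homotopy form of the slice differentials of \cite{HHR}.

\begin{lemma}\label{SMALL}
Let $i=2^l-1$. Then $a_\lambda^ia_\sigma^{2i+1}N(t_l)=0$ in $\pi_\star^{C_4}R_2$. Consequently,
$$R_2/(C_4\cdot t_l^2)\prec_{W_l}R_2,\qquad W_l=i\lambda+(2i+3)\sigma,\qquad\dim W_l<2^{l+2}.$$
\end{lemma}

\begin{proof}
The class lies in $\pi_0^{C_4}Y$, where $Y=S^{i\lambda+(2i+1)\sigma-i\rho_{C_4}}\wedge R_2$. Its geometric fixed points vanish by Lemma \ref{TRANS}, so it comes from $S(\infty\sigma)_+\wedge Y$. The cells of $S(\infty\sigma)$ have isotropy $C_2$, and $Y$ restricts to $\Sigma R_2$ on $C_2$. Hence $S(\infty\sigma)_+\wedge Y$ is $1$-connective, and the class is zero. For the second statement, map $R_2/(C_4\cdot t_l^2)$ to $R_2/(C_4\cdot t_l)$ and apply Lemma \ref{QUOT}.
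\end{proof}

\section{Nilpotence of Euler classes}\label{EULER}
\subsection{Statement of results}
For $m,f\geq2$, put $h=2^{m-1}f$ and
$$\varepsilon=\varepsilon(m,f)=mf\,2^{m+2-f}.$$

\begin{theorem}\label{ORDER}
Let $w\in L_m$ satisfy $\varphi(w)\neq0$, and let $V$ be a free representation of $G$. If $a_VN(w)=0$ in $\pi_\star^GR$, then
$$\dim V\geq(1-\varepsilon)\,2^{h+m}.$$
\end{theorem}

By Lemma \ref{HEIGHT}, this applies to all the powers of $v_h$. The bound is asymptotically attained. In fact, $a_\sigma^{2^{h+1}}v_h=0$ in $\pi_\star^{C_2}\MUR$: this class has trivial geometric fixed points, and the corresponding group of the homotopy orbits is zero by connectivity. Let $\chi=\Ind_{C_2}^G\sigma$, a free representation of dimension $k$. By taking norms,
\begin{equation}\label{UPPER}
a_\chi^{2^{h+1}}N(v_h)=0,
\end{equation}
and here the representation has dimension $2^{h+m}$.

\begin{corollary}
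A strong horizontal vanishing line in the $RO(G)$-graded homotopy fixed point spectral sequence of $N(v_h)^{-1}MU^{((G))}$ has filtration at least $(1-\varepsilon)2^{h+m}-1$. Thus, for every $m$, the value $2^{h+m}-2^m+1$ of \cite{DLS} is asymptotically optimal for this spectrum as $f\to\infty$.
\end{corollary}

\begin{proof}
By \eqref{UPPER} the spectrum is cofree. The class $a_V$ has filtration at least $\dim V$, so it is zero when $\dim V$ reaches the line. There are free representations of every even dimension, and Theorem \ref{ORDER} applies.
\end{proof}

\subsection{Two reductions}
As before, $m\geq2$ and $g=2^{m-2}f$. We put
$$\alpha=\Ind_{C_4}^G\sigma,\qquad\beta=\Ind_{C_4}^G\lambda.$$
Then $\beta$ is free of dimension $k$, while $\alpha$ is a free representation of $G/C_2$ of dimension $k/2$. Neither of them has non-zero $C_4$-fixed vectors. The first reduction trades a power of $a_\beta$ for a much smaller power of $a_\alpha$.

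\begin{proposition}\label{TRADE}
Suppose that $a_\beta^na_\sigma^b\Delta^r$ vanishes in $M$, and let $j\geq 2g$ satisfy $n\leq(2^g-1)(j-2g)$. Then $a_W\Delta^r$ vanishes in $M$, for
$$W=j\alpha+U+(b+2k(f-1))\sigma,$$
where $U$ is a sum of copies of $\alpha$ and $\beta$ with $\dim U\leq k\,2^{g-f+2}$.
\end{proposition}

\begin{proof}
Apply $N_{C_4}^G$ to Corollary \ref{DIVIDE}. We find that $a_\alpha^j\cdot1$ is divisible by $a_\beta^n$ in $P\wedge K'$, where
$$K'=R/(G\cdot w_l^2\colon l<g).$$
So $a_\alpha^ja_\sigma^b\Delta^r$ vanishes in $M\wedge P\wedge K'$. By Corollary \ref{REMOVEP}, it vanishes in $M\wedge K'$. It remains to remove the factors of $K'$.

For $l\leq g-f$ we use the norm of the relation in Lemma \ref{SMALL}. This introduces the representation $U=\sum_{l\leq g-f}\Ind_{C_4}^GW_l$, whose dimension is at most $(k/2)2^{g-f+3}$.

For $g-f<l<g$, the integer $f$ does not divide $l$. Hence $e$ does not divide the weight $2^l-1$ of $w_l$, and $\varphi(w_l)=0$. By Corollary \ref{ABSORB}, each of these $f-1$ factors introduces $2k\sigma$.
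\end{proof}

The second reduction passes to the quotient group.

\begin{proposition}\label{DESCEND}
Suppose that $a_W\Delta^r$ vanishes in $M_m$, and let
$$D\geq\max\{\dim W,\ k\dim W^{C_4}\}.$$
If $V'$ is a free representation of $G_{m-1}$ with $\dim V'>D$, then $a_{V'}a_{W^{C_4}}\Delta^r$ vanishes in $M_{m-1}$.
\end{proposition}

\begin{proof}
Let $d_0$ be the least integer $d\geq0$ with $(rk-d)e\leq D$. We claim that
\begin{equation}\label{LAYERS}
[S^{re\rho_G+1},S^W\wedge\gr^dM_m]^G=0\qquad\text{for }d<d_0.
\end{equation}
This group is a sum of groups $[S^{l\rho_H+1},S^W\wedge\HZ]^H$, with $l|H|=2(rk-d)e>2D$. A cell of $S^W$ with isotropy $J\subset H$ and dimension $i\leq\dim W^J$ contributes $[S^{l\rho_H+1},\Sigma^i\HZ]^J$. By connectivity, this is zero if $l|H|/|J|\geq i$. When $|J|\leq2$, we have $l|H|/|J|>D\geq\dim W$. When $J\supset C_4$, we have $l|H|/|J|>D/k\geq\dim W^{C_4}$. This proves \eqref{LAYERS}.

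It follows that the canonical lift of $a_W\Delta^r$ is already zero in $F^{d_0}M_m$. Let $d_1=\lceil d_0/2\rceil$ and
$$Y=S^{V'+W^{C_4}-re\rho_{G_{m-1}}}\wedge F^{d_1}M_{m-1}.$$
By Lemma \ref{TRANS}, the class $a_{V'}a_{W^{C_4}}\Delta^r\in\pi_0^{G_{m-1}}Y$ becomes zero in the $G/C_4$-spectrum $\Phi^{C_2}Y$. Every non-trivial subgroup of $G_{m-1}$ contains $C_2$, so the class comes from the homotopy orbits of $Y$. But the underlying spectrum of $Y$ has connectivity at least
$$\dim V'-rek+2ed_1\geq\dim V'-(rk-d_0)e\geq\dim V'-D>0.$$
Hence the class is zero.
\end{proof}

The induction starts with the following fact.

\begin{lemma}\label{BASE}
If $d\leq2e$, then $a_\sigma^d\Delta^r$ does not vanish in $M_1$.
\end{lemma}

\begin{proof}
The cells of $S^{d\sigma}$ of positive dimension are free, so
$$[S^{l\rho+1},S^{d\sigma}\wedge\HZ]^{C_2}=0\qquad\text{for }l\geq e.$$
If the class vanished in $M_1$, it would therefore be zero in $F^rM_1$, hence in $\gr^rM_1=S^{re\rho}\wedge\HZ$. But $a_\sigma$ is not nilpotent in $\pi_\star^{C_2}\HZ$.
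\end{proof}

\subsection{Proof of Theorem \ref{ORDER}}

\begin{proof}
Suppose that $a_VN(w)=0$. The classes $N(x_i)$, and $N(t_l)$ for $l\neq f$, vanish in $M_m$. By Lemma \ref{NORMS}, $a_Va_\sigma\Delta^r$ vanishes in $M_m$ for some $r$.

For $q=m,\dots,1$, we construct a free representation $V_q$ of $G_q$, of dimension $d_q$, and an integer $b_q\geq 0$, such that $a_{V_q}a_\sigma^{b_q}\Delta^r$ vanishes in $M_q$. We start with $V_m=V$ and $b_m=1$. We shall take $b_{q-1}=b_q+2^q(f-1)$ for $q\geq3$, and $b_1=0$. All the numbers $b_q+2^q(f-1)$, $q\geq2$, are less than $b:=2^{m+1}f$.

Let $q\geq2$, and write $k=2^{q-1}$ and $g=2^{q-2}f$ during this step. By (E2), we can apply Proposition \ref{TRADE} with
$$n=\Big\lceil\frac{d_q}{k}\Big\rceil,\qquad j=\Big\lceil\frac{d_q}{k(2^g-1)}\Big\rceil+2g.$$
The resulting representation $W$ has $W^{C_4}=b_{q-1}\sigma$. Then we apply Proposition \ref{DESCEND} with
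$$D=jk/2+k\,2^{g-f+2}+kb.$$
This gives $V_{q-1}$, with $d_{q-1}\leq D+2$.

Now put $\delta_q=d_q/2^{2^{q-1}f+q}$. In the notation of the step above,
$$\delta_q=\frac{d_q}{2k\,4^g},\qquad\delta_{q-1}=\frac{d_{q-1}}{k\,2^g}.$$
Since $g\geq f$, we obtain
$$\delta_{q-1}\leq\frac{\delta_q}{1-2^{-g}}+\frac{g+2+b}{2^g}+\frac4{2^f}\leq\frac{\delta_q}{1-2^{-f}}+\frac{b+f+6}{2^f}.$$
So, for $\eta\geq 0$, the inequality $\delta_{q-1}\geq1-\eta$ implies $\delta_q\geq1-\eta-(b+f+7)2^{-f}$. By Lemma \ref{BASE}, $\delta_1\geq1-2^{-f}$. As $f+7\leq b$, we conclude that
$$\delta_m\geq1-2mb\,2^{-f}=1-\varepsilon.\qedhere$$
\end{proof}

\section{Adams--Novikov filtration}\label{FILTRATION}
\subsection{Statement of the result}

\begin{theorem}\label{MAIN}
There is a sequence of integers $n\to\infty$ along which
$$\AN(n)\geq\Big(\frac12-o(1)\Big)\sqrt{\frac{n\log n}{\log\log n}}.$$
In particular, $\AN(n)/\sqrt n$ is unbounded.
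\end{theorem}

The classes will be norms of powers of $a_\sigma v_h$. In this section, smash products are taken over the sphere. The next two subsections take place in Borel equivariant spectra, with trivial actions on $MU$ and $I$.

\subsection{A class of positive filtration}

\begin{lemma}\label{NULL}
The class $a_\sigma v_h\in\pi_\star^{C_2}\MUR$ maps to zero in the Borel $C_2$-spectrum $MU\wedge\MUR$. Hence it lifts to the Borel spectrum $I\wedge\MUR$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the tautological Real line bundle over $\mathbb{CP}^\infty$. The Borel construction on $\mathbb{CP}^\infty$ is $BO(2)$. There $\mathcal L$ becomes the universal plane bundle $\xi$, and $\sigma$ becomes its determinant. Thus $\mathcal L^{\otimes2}\oplus\sigma$ becomes the bundle of traceless Hermitian endomorphisms of $\xi\otimes\mathbb C$, whose sphere bundle is the projective bundle of $\xi\otimes\mathbb C$.

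By the projective bundle theorem, pullback to this bundle is injective on cohomology with coefficients in any local system of $MU$-modules. An Euler class is zero on its own sphere bundle. So the Euler class of $\mathcal L^{\otimes2}\oplus\sigma$ is zero in the Borel theory $E=MU\wedge\MUR$.

This theory is Real oriented, so $E^\star(\mathbb{CP}^\infty)=E^\star[[z]]$ \cite{HUKRIZ}. Under the Thom isomorphism of $\mathcal L^{\otimes2}$, the Euler class is $a_\sigma\cdot[2](z)$. Take the coefficient of $z^{2^h}$.
\end{proof}

\subsection{Permutations}
A norm is a product whose factors are permuted by the group. Over a free complex, the resulting loss of filtration is additive rather than multiplicative, as in the lemma on open covers of Oprea and Strom \cite{OPREASTROM}. The statement is a version of Bruner's theorem on extended powers of Adams resolutions \cite[Chapter IV]{BMMS}. We give a direct proof.

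\begin{proposition}\label{PERMUTE}
Let $Q$ be a finite group, $T$ a finite $Q$-set and $s\geq1$. Let $Z$ be a free $Q$-complex with $\dim Z\leq|T|-s$. Then the map $Z_+\wedge I^{\wedge T}\to S^0$ factors equivariantly through $I^{\wedge s}$, where the action on $I^{\wedge s}$ is trivial.
\end{proposition}

\begin{proof}
The cofibre of $I^{\wedge T}\to S^0$ is the homotopy limit
$$C(T)=\lim_{\emptyset\neq U\subset T}MU^{\wedge U}.$$
Put $[s]=\{1,\dots,s\}$. Let $\mathcal P$ be the poset of tuples $(T_1,\dots,T_s)$ of pairwise disjoint non-empty subsets of $T$, ordered by inclusion. For such a tuple and a non-empty $J\subset[s]$, there is a projection $\bigcup_{i\in J}T_i\to J$. It is natural in both variables. Since $MU$ is a commutative ring spectrum, we get $Q$-equivariant maps under $S^0$
$$C(T)\longrightarrow\lim_{\mathcal P,J}MU^{\wedge\bigcup_{i\in J}T_i}\longrightarrow\lim_{\mathcal P,J}MU^{\wedge J}=F\big(|\mathcal P|_+,C([s])\big).$$
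By taking adjoints and fibres, $|\mathcal P|_+\wedge I^{\wedge T}\to S^0$ factors through $I^{\wedge s}$.

The space $|\mathcal P|$ is the $s$-fold deleted product of the simplex with vertex set $T$. It is $(|T|-s-1)$-connected, by B\'ar\'any, Shlosman and Sz\H{u}cs \cite{BSS}. So there is an equivariant map $Z\to|\mathcal P|$.
\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}

\begin{proof}
Let $m$ be large. Take $f=2m$, $k=2^{m-1}$, $h=kf$ and $g=h/2$. Then $\varepsilon=8m^22^{-m}$ tends to zero. Put
$$i=2^g-1,\qquad U=(2i+1)\alpha,\qquad V=2^{h+1}\chi.$$
Both $U$ and $i\beta$ have dimension less than $k2^g$. The norm of the first relation in Lemma \ref{SMALL} is
\begin{equation}\label{KILLU}
a_Ua_\beta^iN(w_g)=0.
\end{equation}
Let $j=\lfloor(1-\varepsilon)2^{h+1}\rfloor-2^g$, and consider the class
$$c=N_{C_2}^G\big((a_\sigma v_h)^j\big)=a_\chi^jN(v_h)^j.$$
Its restriction to $Z=S(U)\times S(V)$ is an element $\bar c\in\pi_0X$, where
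$$X=F\big(Z_+\wedge S^{j(2^h-1)\rho_G},\,S^{j\chi}\wedge R\big)^G.$$

First, we show that $\bar c\neq0$. Otherwise, the restriction of $c$ to $S(U)$ is divisible by $a_V$, by (E1). By \eqref{UPPER}, the class $N(v_h)c$ then restricts to zero on $S(U)$, so it is divisible by $a_U$. By \eqref{KILLU},
$$a_\chi^ja_\beta^i\,N(v_h^{j+1}w_g)=0.$$
But $j\chi+i\beta$ is free, of dimension $k(j+i)<(1-\varepsilon)2^{h+m}$. This contradicts Theorem \ref{ORDER} and Lemma \ref{HEIGHT}.

Second, we bound the connectivity. Since $Z$ is a finite free $G$-complex, $X$ is built from finitely many shifts of the underlying spectrum of $R$, and it only depends on the Borel structure. Each shift is at least $-\dim Z-2kj(2^h-1)$. Hence $\Sigma^nX$ is connective for
$$n=k\,2^{h+1}(j+2).$$

Third, we bound the filtration. By Lemma \ref{NULL}, the class $(a_\sigma v_h)^j$ lifts to the Borel spectrum $I^{\wedge j}\wedge\MUR$. So $c$ lifts to the Borel spectrum $I^{\wedge T}\wedge R$, where $T=(G/C_2)\times\{1,\dots,j\}$. The group $G/C_2$ acts freely on $S(U)$. By Proposition \ref{PERMUTE}, the restriction of $c$ to $S(U)$ lifts to $I^{\wedge s}\wedge R$, with trivial action on $I^{\wedge s}$, for
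$$s=k(j-2^g).$$
Restrict this lift to $Z$. As $Z$ is finite and free, we obtain a lift of $\bar c$ to $\pi_0(I^{\wedge s}\wedge X)$.

We have shown that $\AN(n)\geq s$. When $m\to\infty$ we have $j\sim2^{h+1}$, so $s^2/n\sim k$. Moreover, $\log_2n\sim2h=4km$ and $\log_2\log_2n\sim m$. Therefore
$$\frac{s^2}{n}\sim\frac{\log n}{4\log\log n},$$
which is the required estimate.
\end{proof}

\section{Further ideas}\label{FURTHER}
\subsection{The true order of growth}
The factor $\log\log n$ appears because Theorem \ref{ORDER} needs $f>m$. If a bound of order $2^{h+m}$ held for some fixed $f$ and all $m$, the proof of Theorem \ref{MAIN} would give a multiple of $\sqrt{n\log n}$. Our argument goes no further than this, since $k$ divides the height $h$. For the same reason it only produces a sparse sequence of degrees. We do not know whether $\AN(n)/\sqrt n$ tends to infinity, nor whether the vanishing curve of the sphere is $O(\sqrt n)$.

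\subsection{Odd primes}
Morava stabilizer groups at an odd prime $p$ also contain large cyclic $p$-groups, so one may ask for an analogue of Theorem \ref{MAIN}. Proposition \ref{PERMUTE} holds at every prime. What is missing is a substitute for Real bordism in Sections \ref{PROPERTIES}--\ref{EULER} and in Lemma \ref{NULL}.

\end{document}
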